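\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\Om{\Omega}
\newcommand\der{\partial}
\newcommand\mcl{\mathcal}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity of transonic shocks]{The sharp regularity threshold for multidimensional transonic shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity theorem for transonic shocks of the steady full Euler system in $\R^n$, $n\ge2$. The incoming flow is smooth, the front is $C^1$, and the flow behind it is a bounded measurable entropy solution which attains its boundary values continuously. If the normal of the front has modulus of continuity $o(|\log r|^{-1/2})$, then the front and the adjacent flow are $C^\infty$. No symmetry and no closeness to a background solution are required. For $n\ge3$ the condition is sharp: arbitrarily near every plane normal shock there is an entropy solution whose normal has modulus $O(|\log r|^{-1/2})$ and whose front is nowhere $C^{1,\alpha}$.
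\end{abstract}
\maketitle

\section{Introduction}
This paper concerns steady flow of an inviscid polytropic gas in $\R^n$, $n\ge2$.

When a de Laval nozzle discharges against a sufficiently high pressure, the supersonic stream in its divergent part ends at a transonic shock \cite[\S147]{CF}. The shock is a free boundary, and there is by now a large theory of its existence, uniqueness and stability. Chen and Feldman \cite{ChF} treated potential flow. Bae and Feldman \cite{BF} solved the problem with prescribed exit pressure, in perturbed cones of any dimension and cross-section, for a non-isentropic potential model. For the full Euler system we mention \cite{LXY,FLY} in two dimensions and \cite{SC,CY,LXuY,WX,W} in three dimensions.

All these results are set in classes of piecewise classical solutions. In \cite{BF}, for example, the front is $C^{1,\alpha}$ and the flow behind it is continuously differentiable in the interior. The conservation laws make sense with much less. So it is natural to ask the basic question about any free boundary: is its smoothness an assumption, or a consequence of the equations?

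For potential flow the subsonic equation is elliptic, and higher regularity of a $C^{1,\alpha}$ shock follows by the hodograph method of Kinderlehrer and Nirenberg \cite{KN}; see \cite{ChF,CFX}. The Euler system is not elliptic in subsonic regions. Entropy and vorticity are transported without smoothing, and weak solutions can be very irregular; see \cite{DS}, and \cite{ChS,EPP,H} for steady flow. This creates a feedback loop. A wrinkled front sheds a rough vortical flow, the Reynolds stress of that flow disturbs the pressure, and the pressure wrinkles the front.

The main purpose of this paper is to decide when the loop can sustain itself. We show that it cannot if the normal of the front has modulus of continuity $o(|\log r|^{-1/2})$. In that case the front is $C^\infty$, and so is the flow near it, although that flow is only assumed to be a bounded entropy solution with continuous boundary values. If $n\ge3$, the loop can sustain itself at the modulus $O(|\log r|^{-1/2})$, even in a uniform stream. To our knowledge, no regularity theorem for transonic Euler shocks was available in a class of weak solutions, and no such rough front was known. The irregular solutions of Riemann problems in \cite{CDK}, for instance, have plane fronts.

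The proofs use several known ideas. The relative entropy method is due to Dafermos \cite{Da} and DiPerna \cite{Di}, and the comparison of a solution with its own mollification goes back to \cite{CET}. A second order elliptic equation for the pressure is used for classical solutions in \cite{SC,CY,LXuY}; we need a form of it without derivatives of the unknowns. The rough front is made of complex Riesz products \cite[Chapter V]{Z}. The flow behind it comes from the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, with the entropy flux included among the unknowns as in \cite{Ma}. The threshold is the borderline of square-Dini summability, familiar from the theory of elliptic measure \cite{FJK}.

In Section \ref{s2} we state the two main theorems and outline their proofs. Section \ref{s3} deals with the front, and Section \ref{s4} with propagation of regularity in subsonic flow. Theorem \ref{T1} is proved in Section \ref{s5}, and Theorem \ref{T2} in Section \ref{s6}. The convex integration argument is given in Appendix \ref{app}.

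\section{Main theorems}\label{s2}
\subsection{Compressible Euler system and entropy solutions}
Fix $\gamma>1$. A state is a point $U=(\rho,u,p)$ of $\mcl U=(0,\infty)\times\R^n\times(0,\infty)$. We set
\[
c=\sqrt{\gamma p/\rho},\qquad B=\frac12|u|^2+\frac{c^2}{\gamma-1},\qquad s=\log\frac p{\rho^\gamma},
\]
and call $U$ subsonic if $|u|<c$. The fluxes are
\[
F^j(U)=(\rho u_j,\ \rho u_ju+p\hat e_j,\ \rho u_jB),\qquad Q^j(U)=-\rho u_js .
\]
Repeated indices are summed. An \emph{entropy solution} in an open set $\Om\subset\R^n$ is a measurable map $U$, with values locally in compact subsets of $\mcl U$, such that
\begin{equation}\label{euler}
\divg F(U)=\der_jF^j(U)=0,\qquad \divg Q(U)\le0\qquad\text{in }\mcl D'(\Om).
\end{equation}

Let a $C^1$ hypersurface $S$ divide $\Om$ into open sets $\Om^\pm$, and let $\nu$ be its unit normal toward $\Om^+$.

\begin{definition}[Transonic shock solutions]\label{D1}
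An entropy solution $U$ in $\Om$ is a transonic shock solution with front $S$ if
\begin{itemize}
\item[(i)] $U=U_-$ in $\Om^-$, where $U_-\in C^\infty(\Om)$ is a solution of \eqref{euler};
\item[(ii)] at every $x\in S$ the limit $U_+(x)=\lim_{\Om^+\ni x'\to x}U(x')$ exists;
\item[(iii)] $u_-\cdot\nu>u_+\cdot\nu>0$ and $|u_+|<c_+$ on $S$.
\end{itemize}
\end{definition}

No continuity is assumed at points of $\Om^+$. By (ii), $U_+$ is continuous, and we may integrate by parts up to $S$, using cutoffs along translates of $S$. In particular the Rankine--Hugoniot conditions $(F^j(U_+)-F^j(U_-))\nu_j=0$ hold.

\subsection{The relative entropy flux and the equation for the pressure}
Put
\[
\Theta=\frac p{(\gamma-1)\rho},\quad F^0=\Bigl(\rho,\rho u,\frac{\rho|u|^2}2+\rho\Theta\Bigr),\quad
W=\Bigl(\gamma-s-\frac{|u|^2}{2\Theta},\frac u\Theta,-\frac1\Theta\Bigr).
\]
It is classical that $\eta=-\rho s$, as a function of $F^0$, has gradient $W$ and positive definite Hessian, and that $DQ^j=W\cdot DF^j$. For states $U$ and $V=(\rho_V,u_V,p_V)$ define
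\begin{align*}
\eta(U|V)&=\eta(U)-\eta(V)-W(V)\cdot(F^0(U)-F^0(V)),\\
Q^j(U|V)&=Q^j(U)-Q^j(V)-W(V)\cdot(F^j(U)-F^j(V)).
\end{align*}
We also need the system with a smooth source $h$:
\begin{equation}\label{source}
\divg F(U)=h,\qquad \divg Q(U)\le W(U)\cdot h .
\end{equation}

\begin{lemma}\label{Lrel}
Let all states lie in a fixed compact convex subset of $\mcl U$. Then
\begin{equation}\label{Qrel}
Q(U|V)=u\,\eta(U|V)+(p-p_V)(u-u_V)/\Theta_V .
\end{equation}
So, for bounded $\xi\in\R^n$ with $u\cdot\xi$ bounded below by a positive constant,
\begin{equation}\label{garding}
Q(U|V)\cdot\xi\ge C^{-1}|U-V|^2-C|p-p_V|^2 .
\end{equation}
If $U$ satisfies \eqref{source} and $V$ is $C^1$, then
\begin{equation}\label{rel}
\divg Q(U|V)\le C|\nabla V||U-V|^2+C|\divg F(V)-h||U-V| .
\end{equation}
\end{lemma}
\begin{proof}
The identities $F^j=u_jF^0+p(0,\hat e_j,u_j)$ and $W\cdot F^0-\eta=p/\Theta$ give \eqref{Qrel}. Since $\eta(U|V)\ge C^{-1}|U-V|^2$, \eqref{garding} follows. By \eqref{source},
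\[
\divg Q(U|V)\le (W(U)-W(V))\cdot h-\der_j[W(V)]\cdot(F^j(U)-F^j(V)).
\]
The matrices $(DW)^TDF^j$ are symmetric. Hence the last product equals $(W(U)-W(V))\cdot\divg F(V)+O(|\nabla V||U-V|^2)$.
\end{proof}

Thus the entropy inequality controls everything except the pressure. To treat the pressure, fix a constant subsonic state $\bar U$, write $v=u-\bar u$, and set
\begin{equation}\label{PT}
\begin{split}
P^j(U)&=(\gamma-1)(\tfrac12|\bar u|^2,-\bar u,1)\cdot F^j(U)=p\bar u_j+\gamma pv_j+\tfrac{\gamma-1}2\rho|v|^2u_j,\\
T^{ij}(U)&=\rho v_iu_j+p\delta_{ij}-\bar c^{-2}\bar u_iP^j(U).
\end{split}
\end{equation}
Then $T^{ij}=\ell^i\cdot F^j$ with constant vectors $\ell^i$. The symmetric part of $T(U)$ is $pa+N(U)$, where $a=I_n-\bar c^{-2}\bar u\otimes\bar u$ is positive definite and
\begin{equation}\label{N}
z\cdot N(U)z=(z\cdot v)\Bigl(\rho\,z\cdot u-\frac{\gamma p}{\bar c^2}z\cdot\bar u\Bigr)-\frac{\gamma-1}{2\bar c^2}\rho|v|^2(z\cdot u)(z\cdot\bar u).
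\end{equation}
In particular $N(\bar U)=0$ and $DN(\bar U)=0$. With $\mcl L=a^{ij}\der_{ij}$, every weak solution of $\divg F(U)=h$ satisfies
\begin{equation}\label{pressure}
\mcl Lp+\der_{ij}N^{ij}(U)=\der_i(\ell^i\cdot h).
\end{equation}

\begin{lemma}\label{Llift}
If a distribution $G$ satisfies $|\langle G,\zeta\rangle|\le b\|D^2\zeta\|_{L^2}$ for all $\zeta\in C_c^\infty(B_1)$, then $G=\mcl Lq_0$ in $B_1$ for some $q_0$ with $\|q_0\|_{L^2(B_1)}\le Cb$.
\end{lemma}
This follows from $\|D^2\zeta\|_{L^2}\le C\|\mcl L\zeta\|_{L^2}$ and the Hahn--Banach theorem.

We shall also use Campanato's theorem \cite{Ca}: if the root mean square distance of a function from polynomials of degree $\le k$ is at most $Cr^\sigma$ on all small balls of radius $r$, where $0<\sigma<k+1$, then the function is locally $C^{\sigma}$ for $\sigma\notin\mathbb Z$. For $k=0$ and $\sigma=1$ it is locally Lipschitz.

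\subsection{Main theorems}
For $x_0\in S$ define
\[
\kappa(x_0)=\limsup_{\substack{x,x'\to x_0\\ x,x'\in S,\ x\ne x'}}|\nu(x)-\nu(x')|\,\bigl|\log|x-x'|\bigr|^{1/2}.
\]

\begin{theorem}[Regularity]\label{T1}
Let $n\ge2$, let $U$ be a transonic shock solution with front $S$, and let $x_0\in S$. There is $\kappa_0>0$, depending only on $n$, $\gamma$ and $U_\pm(x_0)$, so that if $\kappa(x_0)<\kappa_0$, then the following hold after modification of $U$ on a null set.
\begin{itemize}
\item[(a)] In a neighborhood of $x_0$, the front $S$ is $C^\infty$, and $U|_{\Om^+}$ is $C^\infty$ up to $S$.
\item[(b)] Suppose in addition that $U$ is locally Lipschitz and $0<|u|<c$ in $\Om^+$. Then $U$ is $C^\infty$ near every point of $\Om^+$ whose backward streamline tends to $x_0$.
\end{itemize}
\end{theorem}

\begin{remark}
If $S$ is $C^{1,\alpha}$ for some $\alpha>0$, then $\kappa\equiv0$. So every $C^{1,\alpha}$ transonic shock in a nozzle with smooth incoming flow is $C^\infty$ away from the wall. This holds for any shape of the nozzle, however irregular the wall and the exit pressure are.
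\end{remark}

\begin{theorem}[Sharpness]\label{T2}
Let $n\ge3$, and let constant states $U^0_\pm$, with velocities parallel to $\hat e_1$, form a transonic shock solution with front $\{x_1=0\}$. There is $C>0$ so that, for every $\eps>0$, there is a transonic shock solution $U$ in $\R^n$ with $U_-=U_-^0$ and front $S=\{x_1=f(x_2)\}$ for which
\begin{itemize}
\item[(a)] $f$ is periodic, $\|f\|_{C^1}<\eps$, and $|U-U^0_+|<\eps$ in $\Om^+$;
\item[(b)] $U=U_+^0$ for $x_1>\eps$;
\item[(c)] $|f'(y)-f'(y')|\le C\bigl|\log|y-y'|\bigr|^{-1/2}$ for $0<|y-y'|<\frac12$;
\item[(d)] $\kappa(x)\ge C^{-1}$ at every $x\in S$. In particular no open piece of $S$ is $C^{1,\alpha}$ for any $\alpha>0$.
\end{itemize}
\end{theorem}

\begin{remark}
The solution in Theorem \ref{T2} coincides with the plane shock outside a thin slab. Inside the slab we claim no continuity beyond Definition \ref{D1}(ii). We do not claim that the threshold is sharp for $n=2$.
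\end{remark}

\subsection{Framework of the proof of Theorem \ref{T1} and Theorem \ref{T2}}
\quad

(Step 1) The entropy inequality bounds the mean square oscillation of $U$ near $S$ by that of $\nu$ (Lemma \ref{LC}). The conservation laws bound each dyadic frequency component of $\nu$ by the \emph{square} of the oscillation of $U$ (Lemma \ref{LL}).

(Step 2) Different frequencies are orthogonal. So the oscillation $\alpha_j$ of $\nu$ at scale $2^{-j}$ satisfies, roughly, $\alpha_j^2\le C\sum_{i\ge j}\alpha_i^4$. This turns a bound $\alpha_j^2\le b/j$ into $\alpha_j^2\le Cb^2/j$, which is the origin of the threshold. Iteration gives $S\in C^{1,1/4}$, and the same two lemmas then give $S\in C^\infty$.

(Step 3) We continue the downstream flow smoothly to the upstream side of $S$, at the cost of a smooth source. Comparing the result with its mollifications, we propagate smoothness into $\Om^+$.

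(Step 4) For Theorem \ref{T2} we take a front with $\alpha_j^2\sim A^2/j$ whose frequency components are $O(A/j)$. Oblique shocks produce less entropy than normal ones. The deficit permits fluctuations of energy $A^2/j$ at distance $2^{-j}$ from the front. For large $A$ their Reynolds stress is enough to hold the front in place.

\section{Regularity of the free boundary $S$}\label{s3}
\begin{proposition}\label{PS}
Under the assumptions of Theorem \ref{T1}, $S$ is $C^\infty$ near $x_0$.
\end{proposition}

\subsection{Two estimates at the front}
Write $x=(t,y)\in\R\times\R^{n-1}$, and let $B'_r$ denote balls in $\R^{n-1}$. We may assume $x_0=0$ and $\nu(0)=\hat e_1$. Put $U_0=U_+(0)$. Choose $\mu\in(0,1]$ and a closed ball $\mcl V$ about $U_0$ consisting of subsonic states with $u_1>\mu|u|$.

The eigenvalues of $(DF^0)^{-1}DF^1$ are $u_1$ and $u_1\pm c$, so $DF^1(U_0)$ is invertible. By the implicit function theorem, the Rankine--Hugoniot conditions with upstream state $U_-(x)$ and normal $(1,-g)$ have a unique solution $\Phi(x,g)$ near $U_0$. It depends smoothly on $U_-(x)$ and $g$.

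Let $\eps>0$ be small, depending only on $n,\gamma,U_\pm(0)$. After a dilation we have $\overline{B_4}\subset\Om$ and $\Om^+\cap B_4=\{t>f(y)\}\cap B_4$, where $f\in C^1_c(B_5')$, $f(0)=0$, and
\begin{equation}\label{norm}
|\nabla f|\le\eps,\qquad |U-U_0|\le\eps\ \text{ in }\Om^+\cap B_4,\qquad \|\nabla U_-\|_{C^{M_0}(B_4)}\le\eps .
\end{equation}
Here $M_0$ is a large integer depending on $n$. On $S\cap B_4$ we have $U_+=\Phi(x,\nabla f)$. Unless stated otherwise, constants in this section depend only on $n,\gamma,U_\pm(0)$.

\begin{lemma}[The front controls the flow]\label{LC}
For each integer $M\ge1$ there are $\theta\in(0,\frac12)$, $\eps_M>0$ and $C_M$ with the following property. Let $x=(f(y),y)$, $|y|\le1$, $r\le1$, and let $V\in C^1(B_r(x);\mcl V)$ satisfy $r|\nabla V|\le1$. Suppose that $|U-\bar U|+|V-\bar U|\le\eps_M$ in $B_r(x)\cap\Om^+$ for some constant $\bar U\in\mcl V$. Set
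\begin{align*}
E(r)&=\Bigl(r^{-n}\int_{B_r(x)\cap\Om^+}|U-V|^2\Bigr)^{1/2},\\
D(r)&=\Bigl(r^{1-n}\int_{B_r(x)\cap S}|U_+-V|^2\Bigr)^{1/2}+r\sup_{B_r(x)}|\divg F(V)| .
\end{align*}
Then $E(\theta r)\le\theta^ME(r)+C_MD(r)$.
\end{lemma}

For $\psi(Y)=\int e^{i\xi\cdot Y}\hat\psi(\xi)\,d\xi$ with $\hat\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$, we write
\[
[f]_\psi(y_0,r)=r^{-n}\int f(y)\,\psi\Bigl(\frac{y-y_0}r\Bigr)dy .
\]

\begin{lemma}[The flow controls the front]\label{LL}
Let $|y_0|\le1$, and let $f_*$ be a polynomial with $|f_*(y_0)|+|\nabla f_*(y_0)|\le3\eps$. Put $x_*=(f_*(y_0),y_0)$, and let $V\in C^\infty(\overline{B_4};\mcl V)$ satisfy $V(x_*)=\Phi(x_*,\nabla f_*(y_0))$. For $M>n$ and $r\le1$ set
\[
\mcl E^2=\frac1{r^n}\int_{\Om^+\cap B_3}\frac{|U-V|^2\,dx}{(1+|x-x_*|/r)^{M}}+\frac1{r^{n+1}}\int_{B_5'}\frac{|f-f_*|^2\,dy}{(1+|y-y_0|/r)^{M}} .
\]
Then
\[
|[f]_\psi(y_0,r)|\le C(\mcl E^2+r\mcl E+r^M).
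\]
Here $C$ depends also on $M$, $\psi$, the degree and coefficients of $f_*$, and bounds for the derivatives of $V$ and $U_-$ up to an order determined by $M$.
\end{lemma}

We first deduce Proposition \ref{PS} from these lemmas.

\subsection{Proof of Proposition \ref{PS}}
Let $f=f_0+\sum_{j\ge1}f_j$ be a Littlewood--Paley decomposition. Then $f_0$ is smooth with $|D^2f_0|\le C$, and for a fixed $\psi$ as above,
\begin{equation}\label{LP}
|D^lf_j(y)|=2^{j(l-1)}\bigl|[f]_{D^l\psi}(y,2^{-j})\bigr|\qquad(j\ge1,\ l\ge0).
\end{equation}

\textbf{Step 1.} Let $g=\nabla f$, let $g_{y,r}$ be its mean over $B'_r(y)$, and put $\alpha(y,r)^2=\fint_{B'_r(y)}|g-g_{y,r}|^2$. Define
\[
\Lambda(r)=\log(2+1/r),\quad \delta(y)=\tfrac14(\eps^2-|y|)_+,\quad d(y,r)=\min\{1,r/\delta(y)\},
\]
with $d=1$ if $\delta(y)=0$. For $b>0$ consider the statement
\begin{equation}\label{Hb}
\alpha(y,r)^2\le m(y,r)^2:=\frac b{\Lambda(r)}+\eps^2d(y,r)^{1/2}\qquad\text{for all $y$ and all }r>0 .
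\end{equation}
It is trivial for $r\ge\delta(y)$, because $\alpha\le\eps$. Since $\kappa(0)<\kappa_0$, we may choose the dilation in \eqref{norm} so that \eqref{Hb} holds with $b=C\kappa_0^2$. We claim that \emph{if $b$ and $\eps$ are small, then \eqref{Hb} for $b$ implies \eqref{Hb} for $b/2$.}

Assume \eqref{Hb}. With $C$ independent of $b$ and $\eps$,
\begin{equation}\label{slow}
m(y,Kr)\le CK^{1/4}m(y,r)\quad(K\ge1),\qquad \eps r\le m(y,r)\quad(r\le1).
\end{equation}
For $|y|\le1$ and $r\le1$, let $x=(f(y),y)$, and let $E(y,r)$ be the quantity $E(r)$ for the constant $V=\Phi(x,g_{y,r})$. For this $V$ we have $D(r)\le C(\alpha(y,r)+\eps r)$. Also $|g_{y,\theta r}-g_{y,r}|\le C_\theta\alpha(y,r)$. So Lemma \ref{LC} with $M=1$ gives
\[
E(y,\theta r)\le\theta E(y,r)+Cm(y,r).
\]
Iterating from $E(y,1)\le C\eps$ and using \eqref{slow}, we obtain
\begin{equation}\label{Em}
E(y,r)\le Cm(y,r)\qquad(|y|\le1,\ r\le1).
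\end{equation}

\textbf{Step 2.} Apply Lemma \ref{LL} at $y_0=y$. Take for $f_*$ the affine function with gradient $g_{y,r}$ and the same mean as $f$ on $B'_r(y)$, and take $V\equiv\Phi(x_*,g_{y,r})$. Note that $|x_*-x|\le\eps r$.

Let $1\le K\le1/r$. By \eqref{Hb}--\eqref{Em} and the Poincar\'e inequality, the mean squares of $U-V$ on $B_{Kr}(x)\cap\Om^+$ and of $(f-f_*)/r$ on $B'_{Kr}(y)$ are at most $CK^{C(n)}m(y,r)^2$. Summing over dyadic $K$ with $M=M(n)$ large, we get $\mcl E\le C(m(y,r)+r)$. Therefore
\begin{equation}\label{quad}
|[f]_\psi(y,r)|\le C_\psi\bigl(m(y,r)^2+r^2\bigr)\qquad(|y|\le1,\ r\le1).
\end{equation}

\textbf{Step 3.} Fix $y$ and $r<\delta(y)$. On $B'_{2r}(y)$ we have $\delta\ge\delta(y)/2$. So \eqref{LP} and \eqref{quad} give, on this ball,
\[
2^j|f_j|+|\nabla f_j|+2^{-j}|D^2f_j|\le a_j:=C\bigl(m(y,2^{-j})^2+4^{-j}\bigr).
\]
By \eqref{slow}, the oscillation of $\sum_{2^{-j}>r}\nabla f_j$ on $B'_r(y)$ is at most
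\[
Cr\Bigl(1+\sum_{r<2^{-j}<1}2^ja_j\Bigr)\le C\bigl(m(y,r)^2+r\bigr).
\]
For the other frequencies take a cutoff $\chi\ge0$ in $B'_{2r}(y)$ with $\chi=1$ on $B'_r(y)$ and $|\nabla\chi|\le C/r$. If $2^{-j}\le2^{-i}\le r$, then
\[
\Bigl|\int\chi\nabla f_i\cdot\nabla f_j\Bigr|=\Bigl|\int f_j\divg(\chi\nabla f_i)\Bigr|\le Cr^{n-1}2^{i-j}a_ia_j .
\]
Hence
\[
\fint_{B'_r(y)}\Bigl|\sum_{2^{-j}\le r}\nabla f_j\Bigr|^2\le C\sum_{2^{-j}\le r}a_j^2\le C\sum_{2^{-j}\le r}\Bigl(\frac{b^2}{j^2}+\frac{\eps^42^{-j}}{\delta(y)}+16^{-j}\Bigr).
\]
Since $r^2\le\eps^4d(y,r)$, the two estimates yield
\[
\alpha(y,r)^2\le C_*\Bigl(\frac{b^2}{\Lambda(r)}+\eps^4d(y,r)\Bigr),
\]
with $C_*$ independent of $b$ and $\eps$. This proves the claim if $C_*b\le\frac12$ and $C_*\eps^2\le1$, and we fix $\kappa_0$ and $\eps$ accordingly.

Repeating the claim, we get \eqref{Hb} with $b=0$. By Campanato's theorem, $f\in C^{1+1/4}_{\rm loc}(\mcl O)$, where $\mcl O=\{|y|<\eps^2/2\}$.

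\textbf{Step 4.} Suppose that $f\in C^{1+\sigma}_{\rm loc}(\mcl O)$ with $\sigma\ge\frac14$, $\sigma\notin\mathbb Z$, and let $k=\lfloor\sigma\rfloor$. In this step constants may depend on the solution, but they are uniform for $y_0$ in compact subsets of $\mcl O$.

Let $f_*$ be the Taylor polynomial of $f$ at $y_0$ of degree $k+1$. Near $x_*$ set
\begin{equation}\label{formal}
V=\sum_{l=0}^kV_l(y)(t-f_*(y))^l,\qquad V_0(y)=\Phi\bigl((f_*(y),y),\nabla f_*(y)\bigr).
\end{equation}
The graph of $f_*$ is noncharacteristic near $x_*$. So $V_1,\dots,V_k$ can be determined successively to give $\divg F(V)=O(|t-f_*|^k)$. Away from $x_*$ we modify $V$ so that it belongs to $C^\infty(\overline{B_4};\mcl V)$.

At $x=x_*$ we then have $D(r)\le Cr^\sigma$. By Definition \ref{D1}(ii), Lemma \ref{LC} applies with any fixed $M>\sigma$ for all small $r$. Iteration gives $E(r)\le Cr^\sigma$. So $\mcl E\le Cr^\sigma$ in Lemma \ref{LL} if $M$ is large, and
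\[
|[f]_\psi(y_0,r)|\le C_\psi(r^{2\sigma}+r^{\sigma+1})\le C_\psi r^{\sigma+1/4}.
\]
By \eqref{LP}, $f\in C^{1+\sigma'}_{\rm loc}(\mcl O)$ for every $\sigma'<\sigma+\frac14$. By induction, $f\in C^\infty(\mcl O)$. \qed

\subsection{Proof of Lemma \ref{LC}}
Translate and dilate so that $x=0$ and $r=1$. Write $E=E(1)$ and $D=D(1)$. Constants may depend on $M$, but not on $\theta$ or $\eps_M$. In $B_1$,
\[
\divg\bigl[(F(U)-F(V))1_{\Om^+}\bigr]=-1_{\Om^+}\divg F(V)+(F^j(U_+)-F^j(V))\nu_j\,\mcl H^{n-1}|_S .
\]
Apply $\der_i(\ell^i\cdot\ )$, with $\ell^i$ and $N$ formed from $\bar U$. We have $|N(U)-N(V)|\le C\eps_M|U-V|$. Also $\|\nabla\zeta\|_{L^2(S)}\le C\|D^2\zeta\|_{L^2}$ for $\zeta\in C_c^\infty(B_1)$. So Lemma \ref{Llift} gives
\[
q:=(p-p_V)1_{\Om^+}=H+q_0,\qquad \mcl LH=0,\qquad \|q_0\|_{L^2(B_1)}\le C(\eps_ME+D).
\]

Let $H_M$ be the Taylor polynomial of $H$ at $0$ of degree $M$, and let $R\le\frac12$. Then $|H-H_M|\le CR^{M+1}\|H\|_{L^2(B_1)}$ in $B_R$. The set $B_R\cap\Om^-$ contains a ball of radius $R/4$, on which $H=-q_0$. The $L^2$ norm of $H_M$ on this ball controls its norm on $B_R$. Therefore
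\begin{equation}\label{qR}
\|q\|_{L^2(B_R)}\le CR^{M+1+n/2}E+C(\eps_ME+D).
\end{equation}

Now let $\phi=t+\mu|y|$ and $G=\Om^+\cap B_1\cap\{\phi<2\theta\}$. Since $\eps\le\mu/2$, we have $B_\theta\cap\Om^+\subset G\subset B_{C\theta}$. Multiply \eqref{rel} by $(2\theta-\phi)_+$ and integrate over $\Om^+\cap B_1$. By \eqref{garding} with $\xi=\nabla\phi$,
\[
\int_G|U-V|^2\le C\int_Gq^2+C\theta\Bigl(D^2+\int_G|U-V|^2\Bigr).
\]
For small $\theta$ the last integral is absorbed. Then \eqref{qR} gives
\[
E(\theta)\le C\theta^{M+1}E+C\theta^{-n/2}(\eps_ME+D).
\]
Choose first $\theta$ and then $\eps_M$ small. \qed

\subsection{Proof of Lemma \ref{LL}}
Form $a$, $\mcl L$ and $N$ from $\bar U=V(x_*)$. Put $\bar\nu=(1,-\nabla f_*(y_0))$ and $N_-=N(U_-(x_*))$.

\textbf{Step 1.} We construct a test function. For $\xi\in\R^{n-1}\setminus\{0\}$ let $z(\xi)=i(0,\xi)-\lambda(\xi)\bar\nu$. Since $a>0$, the quadratic equation $z\cdot az=0$ has exactly one root $\lambda(\xi)$ with positive real part, and this root is smooth in $\xi$. We claim that
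\begin{equation}\label{lop}
z(\xi)\cdot N_-z(\xi)\ne0 .
\end{equation}

By the Rankine--Hugoniot conditions, $u_--\bar u=d\bar\nu$ at $x_*$ with $d>0$, and $\bar p>p_-$. By \eqref{N}, $z\cdot N_-z$ is a real quadratic form in $z\cdot\bar\nu$ and $z\cdot\bar u$. The coefficients of their squares are $\rho_-d^2>0$ and $-(\gamma-1)\rho_-d^2|\bar\nu|^2/(2\bar c^2)<0$. Hence $z\cdot N_-z=(z\cdot b_1)(z\cdot b_2)$ with real vectors $b_1,b_2$. The quantity $T^{ij}\bar\nu_i\bar\nu_j$ takes the same value at $\bar U$ and at $U_-(x_*)$, so
\[
(\bar\nu\cdot b_1)(\bar\nu\cdot b_2)=\bar\nu\cdot N_-\bar\nu=(\bar p-p_-)\,\bar\nu\cdot a\bar\nu>0 .
\]
Thus $\operatorname{Re}(z(\xi)\cdot b_i)=-\operatorname{Re}\lambda(\xi)\,\bar\nu\cdot b_i\ne0$, which proves \eqref{lop}.

Let $\chi$ be smooth, with $\chi=1$ on $[-1,\infty)$ and $\chi=0$ on $(-\infty,-2]$. For $X=(X_1,Y)$ set
\[
Z(X)=\chi(\bar\nu\cdot X)\int\frac{e^{z(\xi)\cdot X}\,\hat\psi(\xi)}{z(\xi)\cdot N_-z(\xi)}\,d\xi .
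\]
This is a Schwartz function on $\R^n$, with bounds uniform in $x_*$ and $\bar\nu$. It satisfies
\begin{equation}\label{Z}
\mcl LZ=0\ \text{ if }\bar\nu\cdot X\ge-1,\qquad N_-:D^2Z=\psi(Y)\ \text{ if }\bar\nu\cdot X=0 .
\end{equation}
On each plane $\bar\nu\cdot X={\rm const}$, all derivatives of $Z$ are orthogonal to all polynomials in $Y$, because $\hat\psi$ vanishes near $0$.

\textbf{Step 2.} Put $Z_r(x)=r^{2-n}Z((x-x_*)/r)$. Let $G\in C_c^\infty(B_4)$ equal $N(U_-)-N(V)$ on $B_3$, so that $G(x_*)=N_-$. Subtract the equations \eqref{pressure} for $U$ and $U_-$. Test the difference with $Z_r$ times a cutoff supported in $B_3$ and equal to $1$ on $B_2$. This gives
\begin{equation}\label{id}
\int_{t>f}G:D^2Z_r=\int_{\Om^+\cap B_3}\bigl[(p-p_-)\mcl LZ_r+(N(U)-N(V)):D^2Z_r\bigr]+O(r^M).
\end{equation}
Since $|N(U)-N(V)|\le C(|U-V|+|x-x_*|)|U-V|$, the term containing this difference is at most $C(\mcl E^2+r\mcl E)$.

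In $B_3\cap\{t>f_*\}$ we have $\bar\nu\cdot(x-x_*)\ge-C|y-y_0|^2$. There $\mcl LZ_r$ vanishes unless $|y-y_0|^2\ge r/C$, so its integral contributes $O(r^M)$.

Between the graphs of $f$ and $f_*$, for $|y|\le5$, we have $|\bar\nu\cdot(x-x_*)|\le|f-f_*|+C|y-y_0|^2$. So \eqref{Z} gives, in this region,
\[
|\mcl LZ_r|+\Bigl|G:D^2Z_r-r^{-n}\psi\Bigl(\frac{y-y_0}r\Bigr)\Bigr|\le\frac C{r^n}\Bigl(\frac{|f-f_*|}r+r\Bigr)\Bigl(1+\frac{|y-y_0|}r\Bigr)^{-M}.
\]
The integral of the right side over the region is at most $C(\mcl E^2+r\mcl E)$. Since $[f_*]_\psi=0$, \eqref{id} becomes
\[
[f]_\psi(y_0,r)=J(r)+O(\mcl E^2+r\mcl E+r^M),\qquad J(r):=\int_{t>f_*}G:D^2Z_r .
\]

\textbf{Step 3.} In the variables $T=\bar\nu\cdot X$ and $Y$,
\[
J(r)=\int_{\R^{n-1}}\int_{T_*(r,Y)}^\infty G(x_*+rX):D^2Z(X)\,dT\,dY .
\]
Here $T_*=r^{-1}\bigl(f_*(y_0+rY)-f_*(y_0)\bigr)-\nabla f_*(y_0)\cdot Y$ is a polynomial in $(r,Y)$ vanishing at $r=0$. Thus $J$ is smooth on $[0,1]$. Each of its derivatives at $r=0$ is a sum of integrals of polynomials times derivatives of $Z$, taken over $\{T>0\}$ or $\{T=0\}$. These vanish by the orthogonality in Step 1. Hence $J(r)=O(r^M)$. \qed

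\section{Propagation of regularity in subsonic flow}\label{s4}
Let $U_0$ be any subsonic state, with velocity $(u_{0,1},u_0')$, and let $\mu>0$ satisfy $u_{0,1}>\mu|u_0'|$. Set
\[
\phi=t+\mu|y|,\qquad \mcl D=\{t>-3,\ \phi<3\},\qquad \mcl D^-=\mcl D\cap\{t<-1\}.
\]

\begin{proposition}\label{PP}
There is $\eps_*>0$, depending on $n,\gamma,U_0,\mu$, with the following property. Let $U$ satisfy \eqref{source} in $\mcl D$ with $h\in C^\infty(\mcl D)$. Suppose that $|U-U_0|\le\eps_*$ in $\mcl D$ and $U\in C^\infty(\mcl D^-)$.
\begin{itemize}
\item[(a)] If $\|h\|_{C^{2n+5}(\mcl D)}+\|U-U_0\|_{C^{2n+5}(\mcl D^-)}\le\eps_*$, then $U$ is Lipschitz near $0$.
\item[(b)] If $U$ is Lipschitz in $\mcl D$, then $U$ is $C^\infty$ near $0$.
\end{itemize}
\end{proposition}

Fix a closed ball $\mcl V$ about $U_0$ of subsonic states with $u_1>\mu|u'|$, and take $\eps_*$ less than half its radius. Let $r_0=1/(10+10\mu)$ and
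\[
\mcl D_r=\{t>-2-r,\ \phi<2+(1+\mu)r\}.
\]
The $r'$-neighborhood of $\mcl D_r$ lies in $\mcl D_{r+r'}$. For an integer $k>n$ define
\[
\beta(x,r)^2=\min_{\deg P\le k}\fint_{B_r(x)}|U-P|^2,
\]
and let $\beta_0$ be the same quantity with constant $P$. For $\lambda\ge1$ and $r\le r_0$ put
\begin{gather*}
I(r)=\int_{\mcl D_{4r}}e^{-\lambda\phi}\beta(x,r)^2\,dx,\\
H=\|h\|_{C^{k+1}(\mcl D_{5r_0})}+\|U-U_0\|_{C^{k+1}(\mcl D_{5r_0}\cap\{t<-3/2\})}.
\end{gather*}
Constants in this section may depend on $n,\gamma,U_0,\mu$ and $k$.

\begin{lemma}\label{LI}
There are $\vartheta\in(0,\frac1{100})$ and $\omega>0$, independent of $\lambda$, for which the following holds. Let $r\le\min\{r_0,1/\lambda\}$ and $\Gamma\le\omega\lambda$. Suppose that $\beta_0(x,r)\le\Gamma r$ and $\operatorname{osc}_{B_r(x)}U\le\omega$ for all $x\in\mcl D_{2r}$. Then
\[
I(\vartheta r)\le\tfrac12\vartheta^{k-n}I(r)+C_\lambda R^2,\qquad R:=(\Gamma^{k+2}+H)r^{k+1}.
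\]
\end{lemma}

\begin{proof}[\textbf{Proof of Proposition \ref{PP}}]
Let $r_i=\vartheta^ir_0$. Since $B_{r/2}(x)\subset B_r(x')$ for $|x-x'|<r/2$,
\begin{equation}\label{point}
\beta(x,r/2)^2\le C_\lambda r^{-n}I(r)\qquad(x\in\mcl D_{2r}).
\end{equation}

(b) Let $\Gamma$ be the Lipschitz constant of $U$, and let $\lambda=\max\{1,\Gamma/\omega\}$. Lemma \ref{LI} applies at $r_i$ for all large $i$, so $r_i^{n-k}I(r_i)$ is bounded. By \eqref{point}, $\beta(x,r)=O(r^{k/2-n})$ uniformly in $\mcl D_0$. Since $k$ is arbitrary, Campanato's theorem gives $U\in C^\infty(\mcl D_0)$.

(a) Take $k=2n+4$ and $\lambda=1$. We show by induction that
\begin{equation}\label{ind}
I(r_i)\le K^2\eps_*^2r_i^{k-n}
\end{equation}
for a large constant $K$. This is clear for $i=0$. Assume it up to $i$, and let $x\in\mcl D_{2r_i}$.

By \eqref{point}, $\beta(x,r_l/2)\le CK\eps_*r_l^2$ for $l\le i$. Let $P_l$ be the minimizing polynomial on $B_{r_l/2}(x)$. On that ball $|\nabla P_l-\nabla P_{l-1}|\le CK\eps_*r_l$ for $1\le l\le i$, and $|\nabla P_0|\le C\eps_*$. Summing over $l$, we obtain $\beta_0(x,r_i)\le\Gamma r_i$ with $\Gamma=CK\eps_*$.

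If $\eps_*$ is small depending on $K$, then Lemma \ref{LI} applies and $\Gamma^{k+2}+H\le2\eps_*$. Hence
\[
I(r_{i+1})\le\bigl(\tfrac12K^2+C\bigr)\eps_*^2r_{i+1}^{k-n},
\]
with $C$ independent of $K$. This proves \eqref{ind}. Consequently $\beta_0(x,r)\le Cr$ in $\mcl D_0$ for all $r\le r_0$, and $U$ is locally Lipschitz there.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{LI}}]
Choose $\chi\in C_c^\infty(B_1)$ so that convolution with $\chi$ reproduces polynomials of degree $\le k(k+1)$. For $\theta\in(0,\frac1{10})$, let $\mcl S$ denote convolution with $(\theta r)^{-n}\chi(\cdot/\theta r)$. Set $V=\mcl SU$ and $\vartheta=\theta^2$. Dependence of constants on $\theta$ and $\lambda$ is indicated by subscripts.

\textbf{Step 1.} Fix $x\in\mcl D_{2r}$. Let $P$ be the minimizing polynomial and $\bar U$ the mean of $U$ on $B_r(x)$. Write $w=U-P$ and $\beta=\beta(x,r)\le\Gamma r$. Since $P-\bar U$ is the orthogonal projection of $U-\bar U$,
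\[
|P-\bar U|+r|\nabla P|\le C\min\{\omega,\Gamma r\},\qquad |w|\le C\omega\qquad\text{in }B_r(x).
\]
For small $\omega$, all states below lie in $\mcl V$. In $B_{r/2}(x)$ we have $V=P+\mcl Sw$, and
\begin{equation}\label{moll}
|D^l\mcl Sw|\le C\theta^{-n/2}(\theta r)^{-l}\beta\qquad(l\le k+1).
\end{equation}
In particular $|\nabla V|\le C_\theta\Gamma$ there. Since $U-V=w-\mcl Sw$, also
\begin{equation}\label{UV}
\fint_{B_{r/4}(x)}|U-V|^2\le C\beta^2 .
\end{equation}
Expand $F$ at $\bar U$ to order $k+1$. This writes $F(P)$ as a polynomial of degree $\le k(k+1)$ plus a remainder $\mcl R$ with
\begin{equation}\label{taylor}
|\mcl R|+r|\nabla\mcl R|\le C(\Gamma r)^{k+2}\le CrR .
\end{equation}
The same is true of $N(P)$, with $N$ formed from $\bar U$.

\textbf{Step 2.} Put $\mcl G(w)=F(P+w)-F(P)-DF(\bar U)w$. Then
\[
\divg F(V)-h=\divg\bigl(\mcl R-\mcl S\mcl R+\mcl G(\mcl Sw)-\mcl S\mcl G(w)\bigr)+\mcl Sh-h .
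\]
We have $|\mcl G(w)|\le C(\Gamma r+|w|)|w|$. So in $B_{r/2}(x)$,
\begin{align*}
|\nabla\mcl S\mcl G(w)|&\le C_\theta r^{-1}(\Gamma r\beta+\beta^2)\le C_\theta\Gamma\beta,\\
|\nabla\mcl G(\mcl Sw)|&\le C\Gamma|\mcl Sw|+C(\Gamma r+|\mcl Sw|)|\nabla\mcl Sw|\le C_\theta\Gamma\beta .
\end{align*}
With \eqref{taylor} and $|\mcl Sh-h|\le CHr^{k+1}$, this gives
\begin{equation}\label{res}
|\divg F(V)-h|\le C_\theta\Gamma\beta+CR\qquad\text{in }B_{r/2}(x).
\end{equation}

\textbf{Step 3.} We claim that
\begin{equation}\label{pV}
\fint_{B_{r/4}(x)}|p-p_V|^2\le C(\theta^{2k+2}+\omega^2)\beta^2+CR^2 .
\end{equation}
Rescale $B_r(x)$ to $B_1$. In \eqref{pressure}, $N(U)$ is a polynomial up to an error $C(\omega|w|+R)$, and the source is a polynomial up to an error $CR$. By Lemma \ref{Llift}, the pressure component of $w$ equals $q_0+q_1$, where $\|q_0\|_{L^2}\le C(\omega\beta+R)$ and $\mcl Lq_1$ is a polynomial of degree $\le k(k+1)$.

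A fixed power of $\mcl L$ annihilates $q_1$. So interior elliptic estimates give
\[
\|q_1\|_{C^{k+1}(B_{1/2})}\le C\|q_1\|_{L^2(B_1)}\le C(\beta+R).
\]
Since $p-p_V=(q_0-\mcl Sq_0)+(q_1-\mcl Sq_1)$, \eqref{pV} follows.

\textbf{Step 4.} Multiply \eqref{rel} by $\zeta=\lambda^{-1}\bigl(e^{-\lambda\phi}-e^{-\lambda(2+(1+\mu)r)}\bigr)$ and integrate over $\mcl D_r$. There $0\le\zeta\le\lambda^{-1}e^{-\lambda\phi}$ and $\nabla\zeta=-e^{-\lambda\phi}\nabla\phi$. The function $\zeta$ vanishes on the lateral boundary. Near the base, $U$ is smooth and $|U-V|\le CR$. So \eqref{garding} gives
\begin{multline*}
\int_{\mcl D_r}e^{-\lambda\phi}|U-V|^2\le C\int_{\mcl D_r}e^{-\lambda\phi}|p-p_V|^2+C_\lambda R^2\\
+\frac C\lambda\int_{\mcl D_r}e^{-\lambda\phi}\bigl(|\nabla V||U-V|^2+|\divg F(V)-h||U-V|\bigr).
\end{multline*}
Because $\lambda r\le1$, every $G\ge0$ satisfies $\int_{\mcl D_r}e^{-\lambda\phi}G\le C\int_{\mcl D_{2r}}e^{-\lambda\phi(x)}\fint_{B_{r/4}(x)}G\,dx$. Using \eqref{UV}, \eqref{res}, \eqref{pV}, $\Gamma/\lambda\le\omega$ and $R\beta\le\theta^{2k+2}\beta^2+C_\theta R^2$, we obtain
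\begin{equation}\label{glob}
\int_{\mcl D_r}e^{-\lambda\phi}|U-V|^2\le(C\theta^{2k+2}+C_\theta\omega)I(r)+C_{\theta,\lambda}R^2 .
\end{equation}

Finally, for $x\in\mcl D_{4\vartheta r}$, compare $U$ with the Taylor polynomial of $V$ at $x$. By \eqref{moll},
\[
\beta(x,\vartheta r)^2\le2\fint_{B_{\vartheta r}(x)}|U-V|^2+C\theta^{2k+2-n}\beta(x,r)^2 .
\]
Integrating and using \eqref{glob}, we get
\[
I(\vartheta r)\le(C\theta^{2k+2-n}+C_\theta\omega)I(r)+C_{\theta,\lambda}R^2 .
\]
Since $\vartheta^{k-n}=\theta^{2k-2n}$, it remains to choose first $\theta$ and then $\omega$ small.
\end{proof}

\section{Proof of Theorem \ref{T1}: Regularity}\label{s5}
(a) Use the coordinates of Section \ref{s3}. By Proposition \ref{PS}, $S$ and $U_+=\Phi(x,\nabla f)$ are smooth near $0$. Carry out \eqref{formal} to all orders with $f_*=f$, and apply Borel's lemma. This gives a smooth $V$ near $0$ such that $V=U_+$ on $S$ and $\divg F(V)$ vanishes to infinite order on $S$. Set
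\[
\tilde U=U1_{\Om^+}+V1_{\Om^-},\qquad h=1_{\Om^-}\divg F(V).
\]
Then $h$ is smooth. Since $\tilde U$ has the same limit on both sides of $S$, it satisfies \eqref{source} in a full neighborhood of $0$.

For small $\delta>0$ we have $\delta\mcl D^-\subset\Om^-$, and the pair $\tilde U(\delta x)$, $\delta h(\delta x)$ satisfies the hypotheses of Proposition \ref{PP}(a). So $\tilde U$ is Lipschitz near $0$. With a smaller $\delta$, Proposition \ref{PP}(b) shows that $\tilde U$ is $C^\infty$ near $0$.

(b) Let $\Sigma$ be the singular support of $U$ in $\Om^+$, and let $x\in\Sigma$. Rotate so that $u(x)=|u(x)|\hat e_1$. Proposition \ref{PP}(b) is then available with $U_0=U(x)$ and any $\mu>0$. So $\Sigma$ meets $x+\delta\mcl D^-$ for all small $\delta$. On $\mcl D^-$ we have $-3<t<-1$ and $|y|<6/\mu$. Letting $\mu\to\infty$, we find
\[
\liminf_{\delta\to0+}\delta^{-1}\dist(x-\delta u(x),\Sigma)=0\qquad\text{for every }x\in\Sigma .
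\]
By Nagumo's theorem \cite{Na}, a relatively closed set with this property is invariant under the forward flow of the locally Lipschitz field $-u$. By (a), $\Sigma$ does not meet a neighborhood of $x_0$. This proves (b). \qed

\section{Proof of Theorem \ref{T2}: Sharpness}\label{s6}
We regard the fluxes of mass, momentum, energy and entropy as one point
\[
Y=(\mathbb F,\mathbb Q)\in\mathbb Y:=(\R^n\times{\rm Sym}_n\times\R^n)\times\R^n .
\]
We write
\[
Y(U)=(F(U),Q(U)),\qquad Q(Y|V)=\mathbb Q-Q(V)-W(V)\cdot(\mathbb F-F(V)).
\]

\begin{proposition}\label{PC}
Let $n\ge3$. There are $\eps_0,C_0>0$ with the following property. Let $V$, $k$ and $Y$ be continuous in an open set $\mcl O\subset\R^n$, with $|V-U_+^0|\le\eps_0$, $0<k\le\eps_0$ and
\begin{equation}\label{sub}
|\mathbb F-F(V)|\le\eps_0k,\qquad |Q(Y|V)-k\rho_Vu_V|\le\eps_0k^{3/2}.
\end{equation}
Then there is a measurable $U:\mcl O\to\mcl U$ with $|U-V|\le C_0\sqrt k$ such that $(Y(U)-Y)1_{\mcl O}$ is divergence free in $\R^n$.
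\end{proposition}

The proof is in Appendix \ref{app}. In this section we construct $V$, $k$ and $Y$ as functions of $t=x_1$ and $y=x_2$. There are two parameters: a large number $A$, fixed first, and an integer $L_0$, large depending on $A$ and $\eps$. Constants $C$ depend on neither.

\subsection{The front}
Let $L$ run over $L_0,4L_0,16L_0,\dots$. For $L\le j<2L$ set
\[
R_j(y)=\prod_{L\le l<j}\bigl(1+iL^{-1/2}\sin4^ly\bigr),\qquad g_j(y)=\frac AL\sin(4^jy)\operatorname{Re}R_j(y).
\]
For all other $j\ge1$ set $g_j=0$. Let $f_j$ be the primitive of $g_j$ with mean zero, and let $f=\sum f_j$.

\begin{lemma}\label{Lf}
The function $f$ is periodic and $C^1$, with $\|f\|_{C^1}\le CAL_0^{-1/2}$. Moreover
\begin{equation}\label{fj}
|f_j^{(l)}|\le C_l\frac Aj4^{j(l-1)}\quad(l\ge0),\qquad \Bigl|\sum_{l\ge j}g_l\Bigr|\le\frac{CA}{\sqrt j}.
\end{equation}
For every interval $J$ with $|J|\le4^{-L_0}$ and every $\bar g\in\R$,
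\begin{equation}\label{var}
\fint_J|f'-\bar g|^2\ge\frac{A^2}{C\log(1/|J|)} .
\end{equation}
\end{lemma}
\begin{proof}
Each partial product in a block has modulus at most $(1+1/L)^{L/2}<2$. The frequencies of $g_j$ lie in $\{\frac234^j\le|\xi|\le\frac434^j\}$. Bernstein's inequalities give the first bound in \eqref{fj}. The sum of the $g_l$ over an initial part of a block is $AL^{-1/2}$ times the imaginary part of the corresponding product. This gives the second bound and the $C^1$ estimate.

The $g_j$ are orthogonal, and $\operatorname{Re}R_j$ has mean $1$. So the mean square of $g_j$ is at least $A^2/(2L^2)$, and that of a block is at least $A^2/(2L)$.

Given $J$, take the least $L$ with $2\pi4^{-L}\le|J|$. Then $L\le C\log(1/|J|)$. The function $\sum_{j\ge L}g_j$ has period $2\pi4^{-L}$, mean zero, and mean square at least $A^2/(2L)$. The remaining terms have $j<L/2$, so their sum oscillates by at most $CA4^{-L/2}$ over one such period. Disjoint periods cover at least half of $J$, and \eqref{var} follows.
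\end{proof}

By \eqref{fj}, $|f'(y)-f'(y')|\le CA(j^{-1/2}+4^j|y-y'|/j)$ for every $j$. Taking $4^{-j}\sim|y-y'|$ gives Theorem \ref{T2}(c). Part (d) follows from \eqref{var}.

\subsection{The fluxes of mass, momentum and energy}
Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put
\[
\tilde f(\tau,y)=\sum_j\chi(4^j\tau)f_j(y),\qquad \tau_0=4^{-L_0},\qquad \lambda=\log\frac1\tau,\qquad\delta=\frac A\lambda .
\]
Then $\tilde f=0$ for $\tau\ge\tau_0$. For $0<\tau\le\tau_0$, \eqref{fj} gives
\[
|\der_\tau\tilde f|\le C\delta,\qquad |\der_y\tilde f-f'|\le CA\lambda^{-1/2},\qquad |D^l\tilde f|\le C\delta\tau^{1-l}\quad(l=2,3).
\]
So the equation $t=\tau+\tilde f(\tau,y)$ defines a smooth function $\tau(t,y)>0$ in $\Om^+=\{t>f(y)\}$. It is $C^1$ up to $S$ and vanishes there. In the layer $\mcl O=\{0<\tau<\tau_0\}$ it satisfies $|D^l\tau|\le C\delta\tau^{1-l}$ for $l=2,3$.

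Let $\Phi(g)$ be the state behind the plane shock $t=gy$ with upstream state $U^0_-$. Set $V=\Phi(\der_y\tilde f)$. This is the state behind the plane shock with normal $\nabla\tau$. It has the same value $B=B_0$ as $U_-^0$, and $|\nabla V|\le C\delta/\tau$.

Write $\nabla^\perp=(\der_y,-\der_t)$. By the Rankine--Hugoniot conditions, the jumps of the mass and momentum fluxes from $U_-^0$ to $V$, in the $(t,y)$-plane, have the form
\[
a_1(\nabla\tau)\nabla^\perp\tau,\qquad a_2(\nabla\tau)\nabla^\perp\tau\otimes\nabla^\perp\tau,
\]
with smooth scalar functions $a_1,a_2$. Let $m_0\hat e_1$ and $\Pi_-$ be the upstream mass and momentum fluxes. Define the planar components of the downstream fluxes by
\begin{gather*}
m=\nabla^\perp\Psi,\qquad\Psi=m_0y+a_1(\nabla\tau)\tau,\\
\Pi=\Pi_-+\nabla^\perp\otimes\nabla^\perp\bigl(\tfrac12a_2(\nabla\tau)\tau^2\bigr).
\end{gather*}
Take their other components from $F(V)$, and set $\mathbb F=(m,\Pi,B_0m)$. Then
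\begin{equation}\label{FF}
\divg\mathbb F=0\ \text{ in }\Om^+,\qquad |\mathbb F-F(V)|\le C\delta\ \text{ in }\mcl O .
\end{equation}
The field $\mathbb F$ is continuous up to $S$, with boundary values $F(\Phi(f'))$. It equals $F(U_+^0)$ for $t\ge\tau_0$.

\subsection{The flux of entropy}
Let $Q_0=Q(V)+W(V)\cdot(\mathbb F-F(V))$. This is a planar vector field. By \eqref{FF},
\[
\divg Q_0=\der_j[W(V)]\cdot(\mathbb F^j-F^j(V))=O(\delta^2/\tau).
\]
We correct $Q_0$ in the coordinates $(\tau,\Psi)$. They map $\overline{\Om^+}$, in the plane, onto $\{\tau\ge0\}$ by a bi-Lipschitz $C^1$ diffeomorphism with Jacobian $\mcl J=m\cdot\nabla\tau$ close to $m_0$. For a planar field $Z$ put $\hat Z=\mcl J^{-1}(Z\cdot\nabla\tau,Z\cdot\nabla\Psi)$. Then $\divg Z=\mcl J\divg_{\tau,\Psi}\hat Z$ and $\hat m=(1,0)$.

Let $\varrho_\ell\ge0$ be a standard mollifier in $\Psi$, supported in $[-\ell,\ell]$ and at least $1/(C\ell)$ on $[-\ell/2,\ell/2]$. With $\ell=\tau/\lambda$, define
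\[
\mcl P=-\mcl J^{-1}\divg Q_0,\qquad \mcl I(\tau,\cdot)=\int_0^\tau\mcl P(\tau',\cdot)\,d\tau',\qquad k(\tau,\cdot)=\varrho_\ell*\mcl I(\tau,\cdot).
\]
Since $|\mcl P|\le CA^2/(\tau\lambda^2)$, the integral converges and $|\mcl I|\le CA^2/\lambda$.

\begin{lemma}\label{Lk}
If $L_0$ is large, then $C^{-1}A^2/\lambda\le k\le CA^2/\lambda$ for $0<\tau\le\tau_0$.
\end{lemma}
\begin{proof}
Only the lower bound needs proof. Fix $(\tau,\Psi_0)$, and let $\ell,\lambda,\delta$ refer to this $\tau$. Let $\bar V=\Phi(\bar g)$ be the value of $V$ at $(\ell,\Psi_0)$, and put
\begin{align*}
q&=Q_0-Q(\bar V)-W(\bar V)\cdot(\mathbb F-F(\bar V))\\
&=Q(V|\bar V)+(W(V)-W(\bar V))\cdot(\mathbb F-F(V)).
\end{align*}
Then $\divg q=\divg Q_0$. In the box $0<\tau'\le\ell$, $|\Psi-\Psi_0|\le\ell$, the bound on $\nabla V$ gives $|V-\bar V|\le C\delta(1+\log(\ell/\tau'))$. Hence $|q|\le C\delta^2(1+\log(\ell/\tau'))^2$ there.

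Multiply $\mcl P=-\divg_{\tau,\Psi}\hat q$ by $\varrho_\ell(\Psi_0-\Psi)$ and integrate over the box. The terms from the top side and from $\der_\Psi\varrho_\ell$ are $O(\delta^2)$. Also $|\mcl I(\tau,\cdot)-\mcl I(\ell,\cdot)|\le C\delta^2\log\lambda$. On $S$ we have $\Psi=m_0y$. Therefore
\[
k(\tau,\Psi_0)=\int\varrho_\ell(\Psi_0-m_0y)\,G(f'(y))\,dy+O(\delta^2\log\lambda),
\]
where $G(g)=Q(\Phi(g)|\bar V)\cdot(1,-g)$.

By the Rankine--Hugoniot conditions, $F(\Phi(g))\cdot(1,-g)$ is affine in $g$, and its mass component is $m_0$. So $G(g)$ equals $-m_0s(\Phi(g))$ plus an affine function of $g$. The entropy jump across a shock is a function of the square $M_\nu^2$ of the upstream normal Mach number. By the normal shock relations, its derivative with respect to $M_\nu^2$ is
\[
\frac{2\gamma(\gamma-1)(M_\nu^2-1)^2}{M_\nu^2(2\gamma M_\nu^2-\gamma+1)((\gamma-1)M_\nu^2+2)}>0\qquad(M_\nu>1).
\]
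Here $M_\nu^2=M_-^2/(1+g^2)$, where $M_->1$ is the Mach number of $U_-^0$. Thus $G''\ge C^{-1}$ for small $g$. Since $G(g)=O(|g-\bar g|^2)$, it follows that $G(g)\ge C^{-1}|g-\bar g|^2$. Now \eqref{var} gives
\[
k\ge\frac{A^2}{C\lambda}-\frac{CA^2\log\lambda}{\lambda^2},
\]
which proves the lemma for large $L_0$.
\end{proof}

We have $\der_\ell\varrho_\ell=-\der_\Psi(\Psi\varrho_\ell/\ell)$. The difference between $\varrho_\ell$ and the Dirac mass is $\der_\Psi\omega_\ell$, with $\|\omega_\ell\|_{L^1}\le C\ell$. Also $0<\ell'(\tau)\le2/\lambda$. Hence
\[
\zeta:=\ell'(\tau)\,(\Psi\varrho_\ell/\ell)*\mcl I-\omega_\ell*\mcl P
\]
satisfies $\der_\tau k+\der_\Psi\zeta=\mcl P$ and $|\zeta|\le CA^2/\lambda^2$. Let $Z$ be the field with $\hat Z=(k,\zeta)$, and set $\mathbb Q=Q_0+Z$. Then $\divg\mathbb Q=0$ in $\mcl O$, and
\begin{equation}\label{ZZ}
|Z-k\rho_Vu_V|\le C(|\zeta|+k\delta)\le CA^3/\lambda^2 .
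\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Let $Y=(\mathbb F,\mathbb Q)$ in $\mcl O$. Extend it by $Y(U_-^0)$ in $\Om^-$ and by $Y(U_+^0)$ for $t\ge\tau_0$. By \eqref{FF} and the Rankine--Hugoniot conditions, $\divg\mathbb F=0$ in $\R^n$.

The distribution $\divg\mathbb Q$ is concentrated on $S$ and on $\{t=\tau_0\}$. Its densities there, with respect to $dx_2\cdots dx_n$, are $-m_0\bigl(s(\Phi(f'))-s(U_-^0)\bigr)$ and $-m_0k$. Both are negative, so $\divg\mathbb Q\le0$.

In $\mcl O$ we have $Q(Y|V)=Z$. By Lemma \ref{Lk}, \eqref{FF} and \eqref{ZZ},
\[
|\mathbb F-F(V)|\le CA^{-1}k,\qquad |Q(Y|V)-k\rho_Vu_V|\le C\lambda^{-1/2}k^{3/2}.
\]
Fix $A$ large and then take $L_0$ large. Then Proposition \ref{PC} applies and gives $U$ in $\mcl O$. Extend it by $U_-^0$ and $U_+^0$.

Since $Y(U)-Y$ is divergence free, $U$ is an entropy solution in $\R^n$. Since $|U-V|\le C_0\sqrt k\to0$ as $\tau\to0$, Definition \ref{D1} holds with $U_+=\Phi(f')$. Parts (a) and (b) hold for large $L_0$. Parts (c) and (d) were proved after Lemma \ref{Lf}.
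\end{proof}

\appendix
\section{Proof of Proposition \ref{PC}}\label{app}
\textbf{Step 1.} For $V=(\bar\rho,\bar u,\bar p)$ and small $k>0$ consider the states
\begin{equation}\label{states}
U=(\bar\rho+\sqrt k\,\sigma,\ \bar u+\sqrt k\,w,\ \bar p-\varpi k),\qquad(\sigma,w)\in\mcl B .
\end{equation}
The constant $\varpi>0$ and the closed ball $\mcl B\subset\R\times\R^n$ about $0$ are chosen below. Let $K(V,k)\subset\mathbb Y$ be the set of the corresponding $Y(U)$. We claim that, for small $\eps_0$, \eqref{sub} implies
\begin{equation}\label{hull}
Y\in\operatorname{int}\conv K(V,k).
\end{equation}

Rotate so that $\bar u=q\hat e_1$. Put $\mathsf M=q/\bar c$ and $v=u-\bar u$, and denote the last $n-1$ components of a vector by a prime. With $P$ as in \eqref{PT}, there are affine coordinates on $\mathbb Y$ whose values at $Y(U)$ are
\begin{gather*}
\mathbf m=\rho u-\bar\rho\bar u,\qquad \mathbf a=\bar c^{-2}(P(U)-\bar p\bar u),\\
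\mathbf b_{ij}=\rho v_iu_j+(p-\bar p)\delta_{ij}\quad(i\le j),\qquad \mathbf q=Q(U|V).
\end{gather*}
The coordinates $\mathbf m,\mathbf a,\mathbf b$ are linear in $\mathbb F-F(V)$, and $\mathbf q=Q(Y|V)$. Let
\[
\eta_2=\frac{\gamma\sigma^2}{2\bar\rho}+\frac{\bar\rho|w|^2}{2\bar\Theta}=\lim_{k\to0}k^{-1}\eta(U|V).
\]
By \eqref{PT} and \eqref{Qrel}, on the states \eqref{states} we have, uniformly as $k\to0$,
\begin{align*}
k^{-1/2}(\mathbf a,\ \mathbf m_1-\mathbf a_1)&\to(\bar\rho w,\ q\sigma),\\
k^{-1}(\mathbf m'-\mathbf a')&\to\sigma w',\\
k^{-1}\mathbf b_{ij}&\to\bar\rho w_iw_j-\varpi\delta_{ij}\qquad(i\le j,\ j\ge2),\\
k^{-1}(\mathbf b_{11}-q\mathbf a_1)&\to q\sigma w_1+\bar\rho w_1^2-\tfrac{\gamma-1}2\mathsf M^2\bar\rho|w|^2-\varpi(1-\mathsf M^2),\\
k^{-1}\mathbf q_1-q\bar\rho&\to q(\eta_2-\bar\rho),\\
k^{-3/2}\mathbf q'&\to w'(\eta_2-\varpi/\bar\Theta).
\end{align*}
The left sides are again affine coordinates on $\mathbb Y$. In them, \eqref{sub} places $Y$ within $C\eps_0$ of the origin.

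The polynomials on the right, together with $1$, are linearly independent. Indeed the last line is cubic with independent leading terms, and among the quadratic lines only the fourth contains $\sigma w_1$ and only the fifth contains $\sigma^2$.

Take $V=U_+^0$. Consider the uniform probability measure on the centered ellipsoid with second moments
\begin{gather*}
\langle w\otimes w\rangle=\frac\varpi{\bar\rho}I_n,\qquad\langle\sigma w'\rangle=0,\qquad\langle\sigma w_1\rangle=\frac{\varpi\mathsf M^2}q\Bigl(\frac{n(\gamma-1)}2-1\Bigr),\\
\langle\sigma^2\rangle=\frac{2\bar\rho}\gamma\Bigl(\bar\rho-\frac{n\varpi}{2\bar\Theta}\Bigr).
\end{gather*}
This covariance matrix is positive definite for small $\varpi$. Fix such a $\varpi$, and let $\mcl B$ contain the ellipsoid. All the limit polynomials have mean zero. By their independence, every nontrivial linear combination of them is positive somewhere in $\mcl B$. So the convex hull of their values on $\mcl B$ contains a ball about the origin.

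The support function of this hull changes little under uniformly small perturbations of the polynomials. Hence $\conv K(V,k)$ contains a fixed ball about the origin, in the scaled coordinates, for all $V$ near $U_+^0$ and all small $k$. This proves \eqref{hull}.

\textbf{Step 2.} Any two states in \eqref{states} have the same pressure. Since $n\ge3$, there is a unit vector $\xi$ orthogonal to both velocities. So every multiple $\bar Y$ of the difference of their fluxes satisfies $\bar Y\xi=0$. This is the only place where $n\ge3$ is used.

For such $\bar Y$ and $\zeta\in C_c^\infty(\R^n)$, assign to each vector component $b$ and to the matrix component $\Sigma$ of $\bar Y$ the fields
\begin{gather*}
b\,\der_\xi^2\zeta-\xi\,(b\cdot\nabla\der_\xi\zeta),\\
\Sigma\,\der_\xi^2\zeta-(\Sigma\nabla\der_\xi\zeta)\otimes\xi-\xi\otimes(\Sigma\nabla\der_\xi\zeta)+(\Sigma:D^2\zeta)\,\xi\otimes\xi .
\end{gather*}
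They are divergence free. Taking $\zeta=-l^{-2}\chi(x)\cos(l\xi\cdot x)$ with a cutoff $\chi$, we obtain compactly supported divergence free fields
\begin{equation}\label{wave}
\chi(x)\cos(l\xi\cdot x)\,\bar Y+O(1/l)\qquad(l\to\infty).
\end{equation}

\textbf{Step 3.} The rest is the Baire category argument of \cite{DS}. Up to a null set, $\mcl O$ is a disjoint union of open cubes with closures in $\mcl O$, so it suffices to treat one such cube $\mcl C$. Write $K_x=K(V(x),k(x))$. Let $\mcl X_0$ be the set of fields $Y'$ such that $Y'-Y\in C_c^\infty(\mcl C;\mathbb Y)$ is divergence free and $Y'(x)\in\operatorname{int}\conv K_x$ on $\overline{\mcl C}$. By \eqref{hull}, $Y\in\mcl X_0$. The weak $L^2$ closure $\mcl X$ of $\mcl X_0$ is compact and metrizable.

Let $Y'\in\mcl X_0$ and $x\in\mcl C$. Write $Y'(x)=\sum\theta_iY_i$ as a convex combination of at most $\dim\mathbb Y+1$ points of $K_x$, with $\theta_1$ the largest weight. Choose $i$ maximizing $\theta_i|Y_i-Y_1|$, and put $\bar Y=\frac12\theta_i(Y_i-Y_1)$. Then $\dist(Y'(x),K_x)\le C|\bar Y|$ and $Y'(x)\pm2\bar Y\in\conv K_x$. So the segment with ends $Y'(x)\pm\bar Y$ lies in $\operatorname{int}\conv K_x$. By continuity the same $\bar Y$ serves at nearby points.

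By Vitali's covering theorem we can add the waves \eqref{wave} on finitely many disjoint small balls to obtain $Y_l'\in\mcl X_0$ with
\begin{equation}\label{pert}
Y'_l\rightharpoonup Y',\qquad\liminf_{l\to\infty}\|Y_l'-Y'\|_{L^2}^2\ge C^{-1}\int_{\mcl C}\dist(Y'(x),K_x)^2\,dx .
\end{equation}

The identity map from $\mcl X$ to $L^2$ with its strong topology is a pointwise limit of continuous maps, namely mollifications. So it has a point of continuity $Y_*$. Apply \eqref{pert} along a sequence in $\mcl X_0$ converging weakly to $Y_*$, and take a diagonal sequence. Both sequences converge strongly, so $Y_*(x)\in K_x$ almost everywhere.

At given pressure, the mass and momentum fluxes determine the state continuously. Hence $Y_*=Y(U)$ for a measurable $U$ of the form \eqref{states}. On the remaining null set we put $U=V$. Finally, $(Y_*-Y)1_{\mcl C}$ is divergence free in $\R^n$, as a weak limit of such fields. \qed

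\end{document}
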